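# Polynomially accurate approximation of edit distance in near-linear time

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that for every $\gamma>0$, the edit distance between two strings of length $n$ can be computed within a factor of $1+\epsilon$ in time $n^{1+\gamma}\,\mathrm{poly}(1/\epsilon)$. In particular, time $n^{1+\gamma}$ suffices for a factor of $1+n^{-\delta}$, for some $\delta(\gamma)>0$ and all inputs.

## 1 Introduction

We consider how accurately the edit distance $\mathrm{ED}(A,B)$ of two strings of total length $n$ can be approximated in near-linear time. Exact computation takes essentially quadratic time under the Strong Exponential Time Hypothesis (SETH) [BI15].

Subpolynomial and polylogarithmic factors were obtained in near-linear time in [AO12, AKO10], and a constant factor in truly subquadratic time in [CDGKS18], following the quantum algorithm of [BEGHS18]. Brakensiek and Rubinstein [BR20] and Koucký and Saks [KS20] found a transformation of cost $c\cdot\mathrm{ED}(A,B)+n^{1-\delta}$ in time $n^{1+\gamma}$, where $c$ and $\delta$ depend on $\gamma$. Andoni and Nosatzki [AN20] removed the additive term. For each *fixed* $\epsilon$, Mao and Rubinstein [MR26] reached the factor $1+\epsilon$ in time $n^2/2^{\log^{\Omega(1)}n}$, and a recent preprint of OpenAI [Ope26] does so in time $n^{1+o(1)}$.

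Here we make the dependence on $\epsilon$ polynomial.

**Theorem 1 (Main result).** *For every constant $\gamma>0$ there are a constant $C$ and a randomized algorithm that, given $A$, $B$ and $\epsilon\in(0,1)$, runs in time $O(n^{1+\gamma}\epsilon^{-C})$ and, with probability at least $2/3$, returns a transformation of $A$ into $B$ of cost at most $(1+\epsilon)\mathrm{ED}(A,B)$.*

With $\epsilon=n^{-\gamma/C}$, the constant $c$ of [BR20] becomes $1$, and their additive error $n^{1-\delta}$ becomes $n^{-\delta}\mathrm{ED}(A,B)$. Since $\epsilon<1/n$ gives the exact distance, a polynomial dependence on $1/\epsilon$ is necessary under randomized SETH when $\gamma<1$. Our constant $C$ is very large, and we do not obtain time $n\,\mathrm{polylog}\,n$.

### Implication for Longest Common Subsequence

The proof also works when substitutions are forbidden, which gives the following.

**Corollary 2.** *In the same time one can find a common subsequence of length at least $\mathrm{LCS}(A,B)-\epsilon n$, over any alphabet.*

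### Recent work by OpenAI

The preprint [Ope26] makes no claim when $\epsilon$ varies with $n$, and its algorithm reverts to quadratic time once $\epsilon$ is below about $1/\log\log n$. Following [MR26], it uses the fact that an alignment is nearly straight at most scales. Our argument does not use straightness. It shares two ideas with [Ope26]: an entropy-based rule predicts a good path from earlier, cheaper estimates, and a recursive call may examine many subproblems provided it uses earlier estimates of them.

### High-level technical overview

**Step 0: From strings to diagrams.** As in [AKO10], we split $A$ into a tree of blocks and examine few children of each block. The resulting abstract problem is to estimate the best path in a known acyclic graph whose edge rewards are hidden. A *probe* reveals the rewards along one cut, and the probes must be chosen without looking at the graph. We show that $N^\gamma\mathrm{poly}(1/\epsilon)$ probes suffice for $N$ vertices.

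**Step 1: Hubs.** At a small loss, any path can be rerouted through a small set of hubs, in the spirit of [UY91]. This lets us compose schemes for small graphs into schemes for large ones.

**Step 2: A weak scheme.** Estimates improve over time, and later estimates are exponentially more expensive. A maximum-entropy predictor handles the times at which they improve slowly, and recursion handles the few others. This recovers a small constant fraction of the reward with few probes.

**Step 3: Self-improvement.** We combine the weak scheme with any accurate scheme to lower the exponent of the latter by a fixed amount. So constant accuracy needs only $N^{o(1)}$ probes.

**Step 4: Polynomial accuracy.** We apply Step 3, on graphs of constant size, to the difference between a coarse and a fine estimate. This is the principle of multilevel Monte Carlo [Gil08]; see [SW23] for nested versions. The main work is to bound the number of competing vertices, so that no level of the recursion pays a factor $\log N$.

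### 1.1 Roadmap

Section 2 fixes notation. Section 3 defines the probing model and its tools. Section 4 reduces edit distance to the probing problem, and Section 5 solves that problem.

## 2 Preliminaries

### 2.1 Problem definition

$\mathrm{ED}(A,B)$ is the least number of insertions, deletions and substitutions that turn $A$ into $B$. We use a word RAM, and symbols have $O(\log n)$ bits. We write $B[i,j)$ for the substring at positions $i,\dots,j-1$, and $y_+=\max(y,0)$. We assume $A\ne B$ and $\epsilon\ge1/n$, since the other cases can be solved exactly within the time bound.

We use one earlier algorithm. It is the construction in Section 3 of [AO12] (the proof of their Theorem 1.1), run with $\ell$ as its largest length.

**Fact 3 ([AO12]).** *Given a binary string of length $n$ and a length $\ell$, one can compute in time $n^{1+o(1)}$ a vector of dimension $n^{o(1)}$ for each substring of length $\ell$. With high probability, the $\ell_1$ distance between any two of these vectors is within a factor $n^{o(1)}$ of the edit distance between the substrings.*

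For a general alphabet, encode the symbol with bits $b_1b_2\dots$ as $110b_10b_20\cdots0$. The pattern $11$ occurs only at the start of a codeword, so an unedited codeword is matched to a whole codeword. Hence distances change by a factor $O(\log n)$.

Moreover, for a string $A'$ of length $\ell$, the quantity $\mathrm{ED}(A',B[i,i+\ell))+|j-i-\ell|$ is a 3-approximation of $\mathrm{ED}(A',B[i,j))$, where $B$ is padded if necessary. So for constantly many lengths $\ell$, after $n^{1+o(1)}$ preprocessing, we can compute in time $n^{o(1)}$ an integer $U$ with
$$\mathrm{ED}(A',B[i,j))\le U\le\alpha\,\mathrm{ED}(A',B[i,j)),\qquad \log n\le\alpha=n^{o(1)},\tag{1}$$
for any substring $A'$ of $A$ having one of these lengths.

### 2.2 Table of parameters

| Term | Meaning |
|---|---|
| $p\in(1,2]$ | fixed exponent in the price of a probe; constants may depend on it |
| $m,\ d$ | branching factor and depth of the block tree (Section 4) |
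| $2^k$ | bound on the size of a small diagram |
| $W=\lfloor2^k/k^3\rfloor$ | factor by which hubs reduce the size |
| $\kappa=5k$ | delay after which a small diagram can be read in full |
| $\beta=\mathrm e^{-D}$ | smallest reward in the weak scheme |
| $h_j=Z^{-8^j}$ | scales used for polynomial accuracy (Section 5.5) |

## 3 Diagrams, Probes and Hubs

### 3.1 Diagrams and probes

**Definition 1 (Diagram).** A *diagram* is a finite acyclic digraph without parallel edges, with a source and a sink, in which every vertex lies on a source–sink path. Each vertex is placed at a point of $[0,1]^2$, and several may share a point. Each edge is a segment going strictly up and strictly right. The source has height $0$ and the sink has height $1$. The *size* is the number of other vertices.

An edge $e$ has a vertical extent $\mathrm{len}(e)$, a half-open horizontal projection of length $\mathrm{width}(e)$, and a slope. It also has a hidden *reward* $x(e)\in[0,1]$.

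A *path* runs from source to sink, while a *route* may join any two points of the graph. A path $\pi$ defines a probability distribution on edges, giving mass $\mathrm{len}(e)$ to each $e\in\pi$. A *flow* is a convex combination of such distributions. We write $\pi[\varphi]$ and $F[\varphi]$ for averages, and $\mathrm{OPT}(x)=\max_\pi\pi[x]$.

**Definition 2 (Scheme).** The *probe* $(r,\mu)$ has price $\mu^{-p}$. It reveals the reward of every edge of slope at least $\mu$ whose projection contains $r$. A *scheme* draws a random set of probes, independently of the diagram, and computes an output from the diagram and the revealed rewards. Its *price* is the expected total price of its probes. It *estimates $\mathrm{OPT}$ within $\eta$* if its output lies in $[\mathrm{OPT}-\eta,\mathrm{OPT}]$ with probability at least $2/3$.

One set of probes thus serves any number of diagrams. Medians of independent runs reduce the failure probability as usual.

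**Lemma 4 (Reading and sampling).**

(a) *For $\ell\le1$, a set of probes of price $O(\ell^{-p})$ reveals every edge of length at least $\ell$.*

(b) *For $\eta\in(0,1)$ and $R\ge1$, there is a random set of probes of price $O(R/\eta^3)$ with the following property. Let $F$ be a flow, and let $\varphi(e)\in[0,1]$ be known once $e$ is revealed. Then $F[\varphi]$ can be estimated to within $\pm\eta$ with failure probability $2^{-R}$. The estimate is $0$ if $\varphi$ vanishes on the revealed edges.*

*Proof.* The *class* of an edge is the largest power of two $\mu$ not exceeding its slope.

For (a), an edge of length at least $\ell$ has class $\mu\ge\ell/2$ and width above $\ell/(2\mu)$. For each such $\mu$, probe at all multiples of $\ell/(2\mu)$. The price is $\sum_\mu O(\mu^{1-p}/\ell)=O(\ell^{-p})$.

For (b), let $K=O(R/\eta^2)$. For each power of two $\mu\ge\eta/4$, place probes $(r,\mu)$ by a Poisson process of intensity $K\mu$ on $[0,1]$. The price is $O(K/\eta)$. Give such a probe the score
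$$\sum_e\frac{F(e)\varphi(e)}{K\mu\,\mathrm{width}(e)},$$
summed over the edges of class $\mu$ above $r$. A vertical line meets a path at most once, so each score is at most $2/K$. The expected total score is $F[\varphi]$, less the contribution of the smaller classes. These have slope below $\eta/2$, and hence total length at most $\eta/2$ on any path. The Chernoff bound for Poisson sums completes the proof. ∎

**Lemma 5 (Amplification).** *Suppose an output $\rho$ exceeds $\mathrm{OPT}$ with probability at most $\xi/6$. Let $\rho'$ be the $\lceil\xi R\rceil$-th largest of $R$ independent copies. Then $\Pr[\rho'>\mathrm{OPT}]\le2^{-\xi R}$. Also $\mathbb E\psi(\rho')\ge\mathbb E\psi(\rho)-\xi D$ for every nondecreasing $\psi$ whose range has length at most $D$.*

*Proof.* The first probability is at most $\binom R{\lceil\xi R\rceil}(\xi/6)^{\lceil\xi R\rceil}\le2^{-\xi R}$. For the second claim, fewer than $\xi R$ copies exceed $\rho'$. ∎

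### 3.2 Offsets and boxes

Suppose each edge also has a known real *offset*, and let $\mathrm{off}(\pi)$ be the sum of the offsets on $\pi$. The *deficit* of $\pi$ is $\max_{\pi'}\mathrm{off}(\pi')-\mathrm{off}(\pi)$.

**Lemma 6 (Offsets).** *Given a diagram of size $N$, $\tau\ge0$ and $\eta>0$, one can construct a diagram of size at most $(N+1)^2(\tau/\eta+2)$ whose paths are copies of the original paths, drawn in the same place. It contains all paths of deficit at most $\tau$ and none of deficit above $\tau+\eta$.*

*Consequently, a scheme that estimates $\mathrm{OPT}$ within $\eta$ for size $O(N^2/\eta)$ yields one that estimates $\max_\pi(\mathrm{off}(\pi)+\pi[x])$ within $3\eta$, at $O(\log(2/\eta))$ times the price.*

*Proof.* Let $\phi(v)$ be the largest offset of a route from the source to $v$. The numbers $\phi(v')-\phi(v)-\mathrm{off}(v,v')$ are nonnegative, and along a path they sum to its deficit. Round them up to multiples of $\eta/(N+1)$. Make a copy of each vertex for each value of the running sum up to $\tau+\eta$, merge the copies of the sink, and delete useless vertices.

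For the consequence, an optimal path has deficit at most $1$. Try $\tau=0,\eta,\dots,\lceil1/\eta\rceil\eta$ with the same probes. Add $\phi(\mathrm{sink})-\tau-\eta$ to each estimate and take the largest. ∎

A *box* $(X,s)$ consists of a horizontal interval $X$ and a height $s$. After rescaling, one run of a scheme in this box serves every diagram of height $s$ that projects into $X$, at any altitude. Rescaling multiplies the price by $(|X|/s)^p$.

For an edge $e$, let $X(e)$ be a shortest interval $[i2^{-j},(i+2)2^{-j}]$ containing its projection, so that $|X(e)|\le4\,\mathrm{width}(e)$. Suppose the rewards of the edges with $\mathrm{len}(e)\in[\ell,2\ell)$ are *defined* by runs, in the boxes $(X(e),s)$, of a scheme of price $\Pi$. A probe $(r,\mu)$ then needs only boxes with $r\in X$ and $|X|\le8\ell/\mu$. There are $O(1)$ of these of each width. So the probe can be answered, for these edges, at price
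$$O\big(\Pi\,(\ell/s)^p\mu^{-p}\big).\tag{2}$$

### 3.3 Hubs

Let $k$ be large and $W=\lfloor2^k/k^3\rfloor$. Let $G$ have size below $W^h$, where $1\le h\le2k$.

A *strip* is a dyadic interval of heights of length at least $2^{-2k}$. Take a point of $G$ at the bottom of a strip and a point reachable from it at the top; these may be interior points of edges. The union of the routes between them is a *piece*. After rescaling it is a diagram. It is *thin* if its size is below $W^{h-1}$, and *fat* otherwise.

There are $2^{O(k^2)}$ pieces. The greedy algorithm therefore finds a set of $O(Wk^2)<2^k$ vertices, the *hubs*, that meets the interior of every fat piece.

The *reduced diagram* $G^*$ consists of the hubs, the source and the sink. It has an edge $(z,z')$ whenever $z'\ne z$ is reachable from $z$. Let $s(e)$ be the largest power of two not exceeding $\mathrm{len}(e)/k^{40}$. The *strips of $e$* are the strips of length $s(e)$ within the height range of $e$.

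**Lemma 7 (Hubs).** *For every path $\pi$ of $G$ there are a path $\pi^*$ of $G^*$ and, for each $e=(z,z')\in\pi^*$, a route in $G$ from $z$ to $z'$ and a set of* good *strips of $e$. On each good strip the route coincides with $\pi$ and its piece is thin. The good strips have total length $1-O(k^{-20})$.*

*Proof.* Call a strip fat if the piece between the crossing points of $\pi$ is fat. The minimal fat strips have disjoint interiors. Number them from the bottom, and choose a residue class modulo $k^{20}$ of total length at most $k^{-20}$. Inside each chosen strip, reroute $\pi$ through a hub. These hubs define $\pi^*$.

The good strips of $e$ are those that are not fat and do not overlap a chosen strip. Every fat strip contains a minimal one. So, outside the chosen strips, $e$ loses at most $k^{20}$ fat strips and two remainders, each of length at most $s(e)$. The total loss is $O(k^{-20})$. Edges with $s(e)<2^{-2k}$ have no strips, but their total length is at most $2k^{40}2^{-k}$. ∎

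## 4 Reduction to the Probing Problem

The following theorem is proved in Section 5.

**Theorem 8 (Main probing theorem).** *For all $\gamma>0$ and $p\in(1,2]$ there is $C\ge1$ such that the following holds. Let $N$ be a power of two and $\eta\in(0,1)$. Consider diagrams with offsets, with at most $N$ vertices, whose coordinates are multiples of $1/N$. Some scheme of price $O(N^\gamma\eta^{-C})$ estimates $\max_\pi(\mathrm{off}(\pi)+\pi[x])$ within $\eta$, in expected time $O((N/\eta)^C)$.*

### 4.1 Tables

Fix $\gamma\le1$, and take $C$ from Theorem 8 with $p=1+\gamma$. Let $d=\lceil C/\gamma\rceil$, and let $m$ be the least power of two with $m\ge n^{1/d}$. Append a common suffix to both strings so that $|A|=m^d$, and split $A$ into an $m$-ary tree of blocks. Assume $\epsilon\le1/2$.

A *state* $(I,i,j)$ has *cost* $\mathrm{ED}(A_I,B[i,j))$. Its *shift* is the distance from $i$ to the start of the block $I$. Let $b_0$ be the least power of two that is at least the estimate $U$ of (1) for the root state.

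Let $I$ have height $h$, and let $b$ be a power of two with $1\le b\le(20\alpha)^{d-h}b_0$. The *table* $(I,b)$ must report, to within $\pm\epsilon_hb$, the cost of every state of $I$ with cost at most $b$ and shift at most $K_h$. Here $K_d=0$ and $K_{h-1}=K_h+4(20\alpha)^{d-h}b_0$. All shifts and scales are at most $K=O(\alpha)^db_0$.

The table rounds $i$ and $j$ down to multiples of $\max(1,\lfloor\epsilon b\rfloor)$, which changes a cost by at most $2\epsilon b$. It therefore stores $O(K/(b\epsilon^2))$ entries, and only entries of cost at most $2b$ need to be right. At a leaf, an entry is computed exactly by one search for an occurrence of a symbol.

### 4.2 Computing an entry

Consider a stored state $(I,i,j)$ of cost at most $2b$, and put $u=\epsilon b/m$. At the $r$-th boundary between children, $0<r<m$, allow the positions in $[i,j]$ that are within $3b$ of $i+r|I|/m$ and congruent to $i$ modulo $\max(1,\lfloor u\rfloor)$. At boundaries $0$ and $m$ allow only $i$ and $j$.

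A nondecreasing choice of positions gives $m$ child states. Their total cost is at least the cost of $(I,i,j)$. Rounding an optimal alignment gives a choice whose total exceeds that cost by at most $2\epsilon b$.

For a child state $e$ let $w(e)=\lceil U(e)/u\rceil+1$. For the rounded optimal choice, $\sum w(e)\le5\alpha m/\epsilon$. Let $Y$ be the least power of two above this bound, so that $5\alpha b<Yu\le10\alpha b$.

The diagram has a vertex for each boundary $r$, allowed position and integer $0\le c<Y$, drawn at $(r/(2m),c/Y)$. A child state $e$ gives edges that increase $c$ by $w(e)$. The vertices of boundary $m$ are joined to a sink at $(1,1)$ by edges with zero offset and zero reward. Useless vertices are deleted.

If $U(e)<u$, put $\widehat U(e)=U(e)$. Otherwise let $\widehat U(e)$ be the answer of the child's table whose scale is the least power of two at least $U(e)$, truncated to $[0,U(e)]$. Set
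$$\mathrm{off}(e)=-\frac{U(e)}{Yu},\qquad \mathrm{len}(e)\,x(e)=\frac{U(e)-\widehat U(e)}{Yu}.$$
Then $x(e)\in[0,1]$, and a path has value $-\sum\widehat U(e)/(Yu)$.

Apply Theorem 8 with $\eta=\epsilon$ and $N=(m\alpha/\epsilon)^{O(1)}$. Use the same probes for all entries of the table, and take medians of $O(\log n)$ runs. Each table has its own randomness. With high probability all estimates succeed, in all the polynomially many possible tables.

On any path, $\sum\widehat U(e)$ differs from the total cost of the child states by at most $mu+2\epsilon_{h-1}Yu$. Hence we may take $\epsilon_h=20\alpha\epsilon_{h-1}+15\alpha\epsilon$. Since $b_0\le2\alpha\,\mathrm{ED}(A,B)$, the error at the root is at most $O(\alpha)^{d+1}\epsilon\,\mathrm{ED}(A,B)$.

### 4.3 Main algorithm

We compute the root table and, recursively, only the tables that its probes need. Define the *load* of $(I,b)$ to be $|I|/b$.

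A probe $(r,\mu)$ concerns at most one child. An edge with $U(e)\ge u$ and slope at least $\mu$ has $U(e)\ge\mu Yu/(6m)\ge\mu b/(2m)$. So the probe needs tables of total load at most $4|I|/(\mu b)$. Only $\mu\le2m$ matters, and then $1/\mu\le(2m)^\gamma\mu^{-p}$.

Thus the expected load grows by a factor $m^{O(\gamma)}(\alpha/\epsilon)^{O(C)}$ per level, starting from $O(n/b_0)$. The expected time for a table is at most its load times $K(m\alpha/\epsilon)^{O(C)}n^{o(1)}$. The total expected time is therefore
$$n^{1+O(\gamma)+O(C/d)+o(1)}\,\epsilon^{-O(Cd)}=n^{1+O(\gamma)}\epsilon^{-O(Cd)},$$
with absolute constants in the exponents. Divide $\epsilon$ by $O(\alpha)^{d+1}=n^{o(1)}$, decrease $\gamma$, and abort runs that take too long. This gives a $(1+\epsilon)$-estimate of the distance within the time of Theorem 1.

To find a transformation, use divide and conquer as in [Hir75]. Let $\epsilon'$ be a small multiple of $\epsilon/\log n$, and let $\widehat k$ be an upper estimate of the distance within a factor $2$. Split $A$ in the middle. Try the positions of $B$ within $\widehat k$ of that point, at spacing $\max(1,\lfloor\epsilon'\widehat k\rfloor)$. Choose the best using amplified $(1+\epsilon')$-estimates, and recurse on both sides. Each of the $O(\log n)$ levels has total length at most $n$ and loses a factor $1+O(\epsilon')$. This proves Theorem 1.

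Forbidding substitutions only doubles $U$ and changes the formula at the leaves. This proves Corollary 2. ∎

## 5 Probing Schemes and Analysis

### 5.1 Roadmap

Section 5.2 introduces rewards that increase over time, and shows how to compose schemes for them. Section 5.3 builds the weak scheme. Section 5.4 deduces constant accuracy and Section 5.5 polynomial accuracy. Section 5.6 bounds the running time.

### 5.2 Timed schemes

Let the rewards $x_t(e)\in[\beta,1]$ be nondecreasing in a time $t=1,\dots,T$, where $\beta\ge0$ is known. A probe made at time $t$ reveals $x_u(e)$ for all $u\le t$, and its price is multiplied by $2^t$.

A *timed scheme* consists, for each $t$, of a scheme of price at most $2^t$ with output $\rho_t\in[\beta,1]$. It *errs* if $\rho_t>\mathrm{OPT}(x_t)$, and its error probability is measured for each $t$ separately. An extra factor $K$ in the price is removed by *delaying* the outputs by $\lceil\log_2K\rceil$ steps, outputting $\beta$ at first.

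We use two observations repeatedly. A diagram of size $0$ is a single edge, and is solved exactly with delay $O(1)$. In a diagram of size below $2^k$, edges shorter than $2^{-2k}$ have total length at most $2^{-k}$ on any path. By Lemma 4(a), all other edges can be read with delay $\kappa=5k$.

Throughout, Lemma 5 is applied with $\xi=k^{-19}$. It reduces the error probability to $2^{-\mathrm{poly}(k)}$ at a factor $\mathrm{poly}(k)$ in price.

Let $\mathcal S$ be a timed scheme for size below $2^k$, and $\mathcal T$ one for size below $W^{h-1}$. Their *composition* acts on $G$ as follows.

1. For each edge $e$ of $G^*$ and each thin piece in a strip of $e$, run the amplified $\mathcal T$ in the box $(X(e),s(e))$. The piece's value at time $t$ is its largest output at times up to $t$.
2. Give a route between the ends of $e$ the value of its piece on each strip of $e$ where that piece is thin, and the value $\beta$ at all other heights. Let $x^*_t(e)$ be the largest average value of such a route.
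3. Run $\mathcal S$ on $(G^*,x^*)$, carrying out only those runs of $\mathcal T$ that its probes need.

**Lemma 9 (Composition).** *Let $T\le k^{18}$ and $h\le2k$. Suppose $\mathcal S$ and $\mathcal T$ have error probabilities at most $k^{-20}$ and $2k^{-20}$. After a delay of $O(\log k)$, the composition is a timed scheme for size below $W^h$ with error probability at most $2k^{-20}$.*

*Proof.* The rewards $x^*_t$ are nondecreasing in $t$ and independent of the randomness of $\mathcal S$. There are $2^{O(k^2)}$ triples of an edge, a piece and a time. So, except with probability $k^{-20}$, no amplified run errs. In that case $\mathrm{OPT}(G^*,x^*_t)\le\mathrm{OPT}(G,x_t)$.

By (2), summed over the $O(k)$ scales, a probe of $G^*$ is answered at $\mathrm{poly}(k)$ times its price. ∎

### 5.3 A weak scheme

Let $\beta=\mathrm e^{-D}$ with $D\ge1$. The *regret* of a timed scheme is the maximum, over all inputs and paths $\pi$, of
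$$\sum_{t\le T}\big(\pi[\ln x_t]-\mathbb E\ln\rho_t\big).$$
One step of delay adds at most $D$ to the regret. A regret bound for horizon $T$ also holds for shorter horizons, by padding with rewards $1$.

**Lemma 10 (Weak scheme).** *For every $f>0$ there is $H$ such that the following holds for all large $k$ and all $D\ge1$. Some timed scheme for size below $2^k$ and horizon $k^{18}$ has error probability at most $k^{-20}$ and regret at most $(H+fD)k$.*

The point is that $H$ depends on neither $k$ nor $D$.

*Proof.* **Step 1: horizon $T=k^9$ with regret $O(k^{10}+D\log k)$.** At time $t$, sample as in Lemma 4(b). Output the largest value of $\mathrm{len}(e)x_t(e)$ over the revealed edges, or $\beta$ if that is larger. This never errs.

The edges of $\pi$ with $\ln x_t(e)\ge\pi[\ln x_t]-2D/T$ have total length at least $1/T$. At price $\mathrm{poly}(k)$, one of them with length at least $2^{-2k}$ is revealed with probability at least $1-1/T$. So each time contributes $O(k+D/T)$, and the delay is $O(\log k)$.

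**Step 2: from horizon $k^9$ to horizon $T=k^{18}$, adding $O(D\log k)$ to the regret.** Lower the rewards of edges shorter than $2^{-2k}$ to $\beta$, which costs $O(D)$. Put
$$\Delta=D/k^3,\qquad s=k^5,\qquad z_t=\ln x_t,\qquad g_t=\min(z_t-z_{t-\kappa},4\Delta)\quad(t>\kappa).$$
At time $t$, output the largest of $\beta$ and the following candidates.

(i) The value $\mathrm{OPT}(x_{t-\kappa})$.

(ii) For each set of at most $k^9$ times ending with $t$, the amplified output of the given scheme on that subsequence of times.

(iii) For each choice of numbers $a_u,a'_u\in[-D,D]$ ($u\le T$) that are multiples of $D/T$, let $F_t$ be the flow of maximum entropy subject to
$$F[z_u]\ge a_u,\qquad F[g_u]\ge a'_u\qquad(u\le t-\kappa),$$
if these constraints are feasible. The candidate is $\exp$ of an estimate of $F_t[z_t]$ from below, with accuracy $D/T$.

In (ii), if $t$ is the $i$-th time of the subsequence, a probe meant for its $i'$-th time is made at time $t-(i-i')$. So the probes depend only on $i$. In (iii), one sample serves all choices, and $\exp F_t[z_t]\le\mathrm{OPT}(x_t)$ by Jensen's inequality. There are $2^{\mathrm{poly}(k)}$ candidates. Hence a factor $\mathrm{poly}(k)$ in price makes all of them valid simultaneously, at a cost of $O(D\log k)$ in regret.

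Fix $\pi$ and let $y_t=\ln\pi[x_t]\ge\pi[z_t]$. If $\sum_t(y_t-\pi[z_t])\ge\kappa D$, then candidate (i) alone has regret at most $0$. So assume that
$$\sum_t(y_t-\pi[z_t])<\kappa D.\tag{3}$$
Call $t$ *cold* if $s<t\le T-s$ and $y_{t+s}-y_{t-s}\le\Delta$, and *hot* otherwise. There are at most $2sD/\Delta+2s\le k^9$ hot times. Candidate (ii), for the set of hot times, handles these with the regret of the given scheme plus $O(D)$. It remains to show that the cold times contribute $O(D)$.

Let $a_u$ and $a'_u$ be $\pi[z_u]$ and $\pi[g_u]$, rounded down. The feasible sets in (iii) are then convex, nested, and contain $\pi$. By the Pythagorean inequality [Csi75],
$$\mathrm{KL}(F_{t+\kappa}\|F_t)\le\mathrm{Ent}(F_t)-\mathrm{Ent}(F_{t+\kappa}).$$
These divergences therefore sum to at most $\kappa\ln(\#\text{edges})=O(k^2)$.

The inequality $\lambda F'[g]\le\mathrm{KL}(F'\|F)+\ln F[\mathrm e^{\lambda g}]$, with $\lambda=1/(4\Delta k)$, gives
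$$F_t[g_t]\ge(1-1/k)\,a'_t-4\Delta k\,\mathrm{KL}(F_{t+\kappa}\|F_t).$$
Also $F_t[z_t]\ge a_{t-\kappa}+F_t[g_t]$ and $\sum_t\pi[g_t]\le\kappa D$. So the cold times contribute at most
$$O(D)+\sum_{t\text{ cold}}\pi\big[(z_t-z_{t-\kappa}-4\Delta)_+\big].\tag{4}$$

To bound the last sum, fix an edge $e$. For cold $t$, the levels $v\in(z_{t-\kappa}(e),z_t(e)]$ with $|v-y_t|>2\Delta$ have measure at least $(z_t(e)-z_{t-\kappa}(e)-4\Delta)_+$. For such a level there are two cases.

- If $v>y_t+2\Delta$, then $y_u+\Delta<v\le z_u(e)$ for all $u\in[t,t+s]$.
- If $v<y_t-2\Delta$, then $z_u(e)<v<y_u-\Delta$ for all $u\in[t-s,t-\kappa]$.

Both ranges contain at least $s/2$ times, and each level arises for at most $\kappa$ values of $t$. So the sum in (4) is at most
$$\frac{2\kappa}s\sum_u\pi\big[(|z_u-y_u|-\Delta)_+\big].$$
For real $w$ we have $(|w|-\Delta)_+\le3(\mathrm e^w-1-w)/\min(\Delta,1)$. For $w=z_u-y_u$, the $\pi$-average of $\mathrm e^w-1-w$ is $y_u-\pi[z_u]$. By (3), the sum is at most $6\kappa^2k^3D/s=O(D)$.

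**Step 3: induction on $k$.** Let $k\,r(k)>0$ bound the regret for horizon $k^{18}$. Given $k'$, let $k=\lceil\sqrt{k'}\rceil$ and
$$L=\lceil k'/\log_2W\rceil\le(k'/k)\big(1+O(\log k/k)\big).$$
Compose the scheme for $k$ with itself $L$ times, starting from size $0$.

In one composition, Lemma 7 and the concavity of $\ln$ bound $\pi^*[\ln x^*_t]$ from below. It is at least the length-weighted sum of the logarithms of the values of the good pieces, minus $O(Dk^{-20})$. As $\ln x_t\le0$, omitting the other heights does not decrease $\pi[\ln x_t]$. So each composition adds at most $k\,r(k)+O(D\log k)$ to the regret.

The result handles size below $2^{k'}$ and horizon $(k')^9\le k^{18}$. Amplify it and apply Step 2. This gives
$$r(k')\le\big(1+O(\log k/k)\big)\big(r(k)+O(D\log k/k)\big).$$
For $k_0\le k\le k_0^2$, Steps 1 and 2 give $r(k)=O(k_0^{18}+D\log k_0/k_0)$. The scales grow doubly exponentially, so the same bound holds, up to an absolute factor, for all $k\ge k_0$. Choose $k_0$ large in terms of $f$. ∎

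### 5.4 Constant accuracy

Call $\gamma$ *admissible* if, for every $\eta>0$ and all large $k$, some scheme of price at most $2^{\gamma k}$ estimates $\mathrm{OPT}$ within $\eta$ for size below $2^k$. By Lemma 4(a), the exponent $5$ is admissible.

**Lemma 11 (Self-improvement).** *For every $\gamma_0>0$ there is $c>0$ such that, if $\gamma\in[\gamma_0,5]$ is admissible, then so is $\gamma-c/3$. Hence every $\gamma>0$ is admissible.*

Take $H$ from Lemma 10 with $f=\gamma_0/6$, and choose $D$ with $\gamma_0(D/2-2)\ge3H+61$. Put
$$\beta=\mathrm e^{-D},\qquad M=\lceil40/\beta\rceil,\qquad\theta=\beta/M,\qquad g=\lceil\gamma k\rceil,\qquad\omega(t)=\mathrm e^{t/(Mk)}.$$
The number $\beta$ is used only inside calls to Lemma 10. Elsewhere in this section the lower bound on rewards is $0$, and $x_t=\rho_t=0$ for $t\le0$. Fix a constant $L$ and let $T=5Lk$. Asymptotics are for $k\to\infty$.

**Claim 12.** *There is $c\in(0,\gamma_0]$, depending only on $\gamma_0$, and a timed scheme for size below $2^k$ with error probability at most $k^{-20}$, such that for every path $\pi$ and all targets $q(e)\in[0,1]$,*
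$$\sum_{t\le T}\omega(t)\,\mathbb E(\pi[q]-\rho_t)_+^2\le\mathrm e^{(\gamma-c)/M}\sum_{t\le T}\omega(t)\,\pi\big[(q-x_t)_+^2\big]+o(k).$$

*Proof.* Set the rewards and targets of edges shorter than $2^{-2k}$ to $0$, which affects only the $o(k)$ term. For the analysis, give the other edges reward $1$ after time $T$, and let the scheme continue until time $T+4Mk$. At time $t$ it outputs the largest of $0$ and the following candidates.

(i) An estimate of $\mathrm{OPT}(x_{t-g})$ within $o(1)$, by admissibility.

(ii) For each $t_0\in[t-4Mk,t-\kappa)$ and each power of two $\sigma\in[1/k,1]$, read $x_{t_0}$. Apply Lemma 6 with offsets $\mathrm{len}\cdot x_{t_0}$ and $\tau=\eta=4\theta\sigma$, obtaining a diagram of size below $2^{3k}$. On it, run the weak scheme over the times after $t_0+\kappa$, with rewards
$$w_t=\min\big(1,\ \beta+(x_t-x_{t_0})/\sigma\big).$$
If its output is $\widetilde w_t$, the candidate is $\mathrm{OPT}(x_{t_0})-8\theta\sigma+\sigma(\widetilde w_t-\beta)$.

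Every path of that diagram has deficit at most $8\theta\sigma$. So candidate (ii) is at most $\mathrm{OPT}(x_t)$ unless the weak scheme errs. With amplification, the price is $\mathrm{poly}(k)2^t$. The resulting delay of $O(\log k)$ changes the left side by $o(k)$, and we ignore it.

Let $E_t=(q-x_t)_+$. Let $\bar E_t$ and $V_t$ be its mean and variance under $\pi$, and put $\Phi=\sum_t\omega(t)\bar E_t^2$. The sum on the right of the claim equals $\Phi+\sum_t\omega(t)V_t$. Define
$$\mathrm{gain}_t=\bar E_{t-g}^2-\mathbb E\min\big(\bar E_{t-g},(\pi[q]-\rho_t)_+\big)^2\ \ge0.$$
By candidate (i), the left side of the claim is at most
$$\mathrm e^{g/(Mk)}\Phi-\sum_t\omega(t)\,\mathrm{gain}_t+o(k).$$
It therefore suffices to prove, for a constant $c'>0$ depending only on $\gamma_0$, that
$$\sum_t\omega(t)(V_t+\mathrm{gain}_t)\ge c'\Phi-o(k).\tag{5}$$
Indeed $\mathrm e^{g/(Mk)}\le2$, so we can then take $c=\min(\gamma_0,Mc'/2)$.

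*Windows.* Let $a_j=\bar E_{jMk}$ and $\Sigma=\sum_j\mathrm e^ja_j^2$, so that $\Phi\le\mathrm eMk\Sigma$. Call $j$ *steep* if $a_{j+2}\le a_j/2$ and $a_{j-1}\le4a_j$. Indices that fail the first condition contribute at most $(4/\mathrm e^2)\Sigma$. Those that fail the second contribute at most $(\mathrm e/16)\Sigma$. So steep indices contribute at least $\Sigma/4$.

We show that for steep $j$ with $a=a_j\ge4/k$,
$$\sum_{(j-1)Mk\le t<(j+4)Mk}(V_t+\mathrm{gain}_t)\ge\theta^2a^2Mk/4-o(k).\tag{6}$$
Each time lies in five such ranges, and only $O(L)$ steep indices have $a_j>0$. So (6) implies (5).

We may assume $\sum V_t\le\theta^2a^2Mk/4$ over this range. Consider the times $t_0\in[(j-1)Mk,jMk)$. The drops $\bar E_{t_0}-\bar E_{t_0+\kappa}$ sum to at most $4\kappa a$, so at most $Mk/2$ of them exceed $\beta a$. Hence at least $Mk/4$ of these times satisfy
$$\bar E_{t_0}-\bar E_{t_0+\kappa}\le\beta a,\qquad V_{t_0}\le\theta^2a^2.\tag{7}$$

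Suppose that all such times have $\mathrm{OPT}(x_{t_0})>\pi[q]-\bar E_{t_0}+\theta a$. Since $\bar E_{t_0}\ge a$, candidate (i) gives $\mathrm{gain}_{t_0+g}\ge\theta a^2-o(1)$ for each of them, and (6) follows.

*Using the weak scheme.* Otherwise, fix $t_0$ satisfying (7) and $\mathrm{OPT}(x_{t_0})\le\pi[q]-\bar E_{t_0}+\theta a$. Take $\sigma\in(a/4,a/2]$. The deficit of $\pi$ is at most $\theta a\le4\theta\sigma$, so $\pi$ is present in the diagram of candidate (ii).

All sums below are over $t\in(t_0+\kappa,t_0+4Mk]$. Let
$$\bar w_t=\min\big(1,\ \beta+(\bar E_{t_0}-\bar E_t)/\sigma\big).$$
We have $x_t-x_{t_0}\ge E_{t_0}-E_t\ge0$. The map $v\mapsto\ln\min(1,\beta+v/\sigma)$ is nondecreasing and $1/(\beta\sigma)$-Lipschitz for $v\ge0$. By Cauchy–Schwarz,
$$\sum\big(\ln\bar w_t-\pi[\ln w_t]\big)\le\frac{\sum(\sqrt{V_t}+\sqrt{V_{t_0}})}{\beta\sigma}\le\frac{5\theta aMk}{\beta\sigma}\le20k.$$

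For $t_0\le t\le t_0+\kappa$ we have $\bar w_t\le5\beta$, by (7). For the last $g$ times of the sum we have $\bar w_t=1$, because $a_{j+2}\le a/2$. Telescoping gives $\sum(\ln\bar w_t-\ln\bar w_{t-g})\ge g(D-2)$. With Lemma 10 and the choice of $D$,
$$\mathbb E\sum(\ln\widetilde w_t-\ln\bar w_{t-g})\ge g(D-2)-20k-3(H+fD)k-o(k)\ge40k.$$

Both arguments of $\ln$ are at least $\beta$, so $\mathbb E\sum(\widetilde w_t-\bar w_{t-g})_+\ge40\beta k$. Put $\iota_t=(\widetilde w_t-\bar w_{t-g}-8\theta)_+$. Then
$$\mathbb E\sum\iota_t\ge40\beta k-32\theta Mk=8\beta k.$$

If $\iota_t>0$ then $\bar w_{t-g}<1$, and so
$$\bar E_{t-g}=\bar E_{t_0}-\sigma(\bar w_{t-g}-\beta)\ge a/2\ge\sigma\iota_t.$$
In this case candidate (ii) gives $\pi[q]-\rho_t\le\bar E_{t-g}-\sigma\iota_t$. Therefore $\sum\mathrm{gain}_t\ge(a/2)\sigma\cdot8\beta k\ge\beta a^2k$, which implies (6). ∎

*Proof of Lemma 11.* Given rewards $x$, set $x_t=x$ for $t\ge1$. Compose the scheme of Claim 12 with itself $L$ times, starting from size $0$. After $h$ compositions, let $\Phi_h$ be the maximum, over inputs and paths, of
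$$\sum_{t\le T}\omega(t)\,\mathbb E(\pi[x]-\rho_t)_+^2.$$
Then $\Phi_0=O(Mk)$.

In a composition, define the target of $e\in\pi^*$ by letting $\mathrm{len}(e)q(e)$ be the reward of $\pi$ on the good strips of $e$. By Lemma 7, $\pi^*[q]\ge\pi[x]-o(1)$. By convexity and Lemma 5, the expected sum on the right of Claim 12 is at most $\Phi_{h-1}+o(k)$. Hence
$$\Phi_h\le\mathrm e^{(\gamma-c)/M}\Phi_{h-1}+o(k).$$

Let $t=\lceil(\gamma-c/2)Lk\rceil$ and output $\rho=\max_{u\le t}\rho_u$. Since $\sum_{u\le t}\omega(u)\ge Mk\,\omega(t)$,
$$\mathbb E(\mathrm{OPT}-\rho)_+^2\le\frac{\Phi_L}{Mk\,\omega(t)}=O\big(\mathrm e^{-cL/(2M)}\big)+o(1).$$
Also $\rho\le\mathrm{OPT}$ with probability $1-o(1)$. A large constant $L$ therefore gives any prescribed accuracy. The price is at most $2^{t+1}$, and the scheme handles size below $W^L=2^{Lk(1-o(1))}$. So $\gamma-c/3$ is admissible. ∎

### 5.5 Polynomial accuracy

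Fix $\gamma\le1$ and $\nu=40/\gamma$. In this section every edge has length $1/N$, where $N$ is a power of two, and the sink may have height below $1$.

Let $\mathrm{val}(v,v')$ be the largest reward $\sum\mathrm{len}(e)x(e)$ of a route from $v$ to $v'$, and let $G[v,v']$ be the union of these routes. Let $J(G,\tau)$ be the set of vertices on paths of reward at least $\mathrm{OPT}-\tau$. Call $G$ *$(S,\lambda)$-narrow* if
$$|J(G,u\lambda)|\le Su^\nu\qquad\text{for all }u\ge1.$$
If such a $G$ has a path of reward at least $\mathrm{OPT}-\lambda$ through $v$ and $v'$, then
$$|J(G[v,v'],\tau)|\le|J(G,\lambda+\tau)|\le S(1+\tau/\lambda)^\nu.\tag{8}$$

**Lemma 13.** *There are constants $\Gamma,C$ such that for all $S\ge1$, $N$ and $\lambda>0$, some scheme $\mathrm{Est}(S,N,\lambda)$ has price at most $\Pi=\Gamma(SN)^\gamma\lambda^{-C}$ and the following properties. Its output is at most $\mathrm{OPT}$ with probability at least $0.9$. If $G$ is $(S,\lambda)$-narrow, its output is at least $\mathrm{OPT}-\lambda$ with probability at least $0.9$.*

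*Proof.* Choose a large constant $P$, then a much larger power of four $Z$, and let $C=\lceil3\log Z/\log P\rceil$. We may assume
$$C\ge100,\qquad P^C\ge Z^3,\qquad20^C\le Z^{\gamma/8}.$$
In this proof $o(1)$ refers to $Z\to\infty$, and hidden constants may depend on $\gamma$ and $P$.

We use induction on $N$ and, for fixed $N$, downward induction on $\lfloor\log_2\lambda\rfloor$. If $\lambda\ge1$, output $0$. If $N<Z$ or $S^\gamma\ge N^2$, read everything at price $O(N^2)\le\Pi$, for suitable $\Gamma$.

Otherwise put $h_j=Z^{-8^j}$. The *stages* are $j=0,\dots,j^*$, where $j^*$ is the first index with $Sh_j^\nu<1$. Since $N\ge Z$ and $S<N^{\nu/20}$, all these $h_j$ are at least $1/N$.

**Lists.** For stage $j$, sample each vertex with probability $\min(1,h_j^{-\nu-1}/S)$. Let $u$ range over the powers of two from $1/h_j$ up to the first for which $u\lambda\ge1$. For each $u$, estimate $\mathrm{val}(\mathrm{source},v)$ and $\mathrm{val}(v,\mathrm{sink})$ using $\mathrm{Est}((2u)^\nu S,N,u\lambda)$, with medians reducing the failure probabilities to $u^{-2\nu}$. The *score* of $v$ is the minimum, over $u$, of the sum of the two estimates plus $2u\lambda$. The list $\mathcal L_j$ consists of the $h_j^{-2\nu-3}$ sampled vertices of highest score, or all sampled vertices if there are fewer.

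**Estimates.** A *stage-$j$ pair* $(v,v')$ consists of vertices from $\mathcal L_0\cup\dots\cup\mathcal L_j$, the source and the sink, with $v'$ reachable from $v$ and at most $\sqrt{h_j}$ higher. Let $s$ be the least power of two that is at least both $h_j$ and this height difference.

An $(S',\lambda')$-estimate of the pair is $s$ times the median of $O(\log(1/h_j))$ runs of $\mathrm{Est}(S',Ns,\lambda')$ on $G[v,v']$, in a box of height $s$. We use two for each pair:

| | coarse | fine |
|---|---|---|
| $j=0$ | $(2^\nu S,\ P\lambda)$ | $(2^\nu S,\ \lambda/20)$ |
| $j\ge1$ | $(2^\nu S,\ \lambda h_{j-1}^{-1/4})$ | $(Sh_{j-1}^\nu,\ \lambda/20)$ |

There are $h_j^{-O(\nu)}$ stage-$j$ pairs. So with probability $1-o(1)$, every estimate is at most $\mathrm{val}$, and is at least $\mathrm{val}-\lambda's$ whenever the rescaled $G[v,v']$ is $(S',\lambda')$-narrow. All but the fine estimates of stage $0$ are computed outright, in the boxes $([0,1],s)$.

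**Output.** Form the reachability diagram on $\mathcal L_0$, the source and the sink. Let $\mathrm{off}(e)$ be the best total of the outright estimates along a chain of list vertices joining the ends of $e$, where a reachable pair without an estimate counts as $0$. For $h_0\le\mathrm{len}(e)\le\sqrt{h_0}$, define the hidden reward
$$x'(e)=\min\left(1,\ \frac{(\mathrm{fine}(e)-\mathrm{off}(e))_+}{2P\lambda\,\mathrm{len}(e)}\right),$$
with the fine estimate made in the box $(X(e),s)$. Other edges have reward $0$. If the sink is below height $1$, append a last edge with no reward, at a constant factor in price.

This diagram has size $Z^{O(\nu)}$. By Lemmas 11 and 6, a scheme of price at most $Z^{\gamma/8}$ estimates
$$\max_\pi\big(\mathrm{off}(\pi)+2P\lambda\,\pi[x']\big)$$
within $\lambda/10$, with probability at least $0.99$. Output its result. If no estimate exceeds the corresponding $\mathrm{val}$, this maximum is at most $\mathrm{OPT}$. This proves the first property.

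**Price.** In units of $\Pi$, the parts cost as follows.

- The lists cost $\sum_j\sum_uO(\log u)(2u)^{40}u^{-C}$.
- Stage $j\ge1$ costs $O\big(h_{j-1}^{-16}\log^2(1/h_j)\,(h_{j-1}^{C/4}+20^Ch_{j-1}^{40})\big)\le h_{j-1}$.
- The coarse estimates of stage $0$ cost $O(Z^2P^{-C}\log^2Z)$.
- The fine estimates of stage $0$ are made only when probed. By (2) and $s\le Z^{-1/2}$, they cost $O(Z^{\gamma/8}\cdot20^C\cdot Z^{-\gamma/2}\log^2Z)$.

The total is $o(1)$, as required.

**The lists contain what is needed.** From now on let $G$ be $(S,\lambda)$-narrow. By (8), a fixed vertex of $J(G,\lambda)$ has score at least $\mathrm{OPT}-\lambda$, except with probability $O(h_j^{2\nu})$.

Consider the vertices whose best path falls short of $\mathrm{OPT}$ by an amount in $(3u\lambda,6u\lambda]$. There are at most $S(6u)^\nu$ of them, and each reaches that score with probability at most $2u^{-2\nu}$. At most $S(3/h_j)^\nu$ vertices fall short by $3\lambda/h_j$ or less. So the expected number of sampled vertices reaching that score is $O(h_j^{-2\nu-1})$. Except with probability $O(h_j^2)$, all of them belong to $\mathcal L_j$.

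**A comparison path.** Start with an optimal path, regarded as one *open* segment. At stage $j$, call a subpath $Q$ of height $h_j$ *wide* if at least $Sh_j^\nu$ vertices lie on routes between its ends whose reward is at least that of $Q$ minus $\lambda h_j^2$.

Scan each open segment upward. Repeatedly pick the lowest wide subpath that is at distance at least $h_j$ from the previous pick and from both ends of the segment. Reroute it through a sampled vertex of the kind just described, losing at most $\lambda h_j^2$, and cut the segment at that vertex. Resulting segments of height at most $\sqrt{h_j}$ become *finished*, and the others stay open. At stage $j^*$ every subpath is wide, so nothing stays open.

Stage $j$ makes at most $1/h_j$ picks, so the total loss is $o(1)\lambda$. In particular, all cut vertices lie in $J(G,\lambda)$.

The picks of a stage are determined before its sample and scores are exposed. Each pick lacks a suitable sampled vertex with probability at most $\mathrm e^{-1/h_j}$. Thus, with probability $1-o(1)$, the construction succeeds and every vertex cut at stage $j$ lies in $\mathcal L_j$.

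The ends of a segment finished at stage $j$ then form a stage-$j$ pair. Its height is at least $h_j$, and hence at least $s/2$, unless the whole diagram has height below $h_0$. In that exceptional case the coarse estimate loses only $P\lambda h_0=o(1)\lambda$. By (8), the pair is $(2^\nu S,\lambda')$-narrow whenever $\lambda's\le\lambda$. This covers all coarse estimates and the fine estimates of stage $0$. We consider three kinds of finished segments.

*Segments finished at stage $0$.* Here $\mathrm{off}(e)\ge\mathrm{val}-2P\lambda\,\mathrm{len}(e)$. So the edge has value at least $\mathrm{val}-\lambda\,\mathrm{len}(e)/10$.

*Segments finished at stage $j\ge1$ that come within $3h_{j-1}$ of an end of their open segment.* There were at most $h_{j-1}^{-1/2}$ open segments, so these have total height at most $8h_{j-1}^{1/2}$. Their coarse estimates lose at most $16\lambda h_{j-1}^{1/4}$ in total. The sum over $j$ is $o(1)\lambda$.

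*Other segments $(v,v')$ finished at stage $j\ge1$.* Such a segment, together with the two picks at its ends, lies in the height range of a subpath $Q$ of the open segment. We can take $Q$ of height $h_{j-1}$ and at distance at least $2h_{j-1}$ from both ends. By the greedy rule, $Q$ was unchanged and not wide at stage $j-1$. The two reroutings lose at most $2\lambda h_j^2$. Therefore
$$|J(G[v,v'],\tau)|<Sh_{j-1}^\nu\qquad\text{for }\tau\le\lambda h_{j-1}^2/2.$$

Now let $\tau=u\lambda s/20$ be larger than this threshold. Since $s\le h_{j-1}^4$, we have $u\ge h_{j-1}^{-2}/2$, and hence $1+\tau/\lambda\le uh_{j-1}$. So (8) gives the bound $Sh_{j-1}^\nu u^\nu$. The rescaled pair is thus $(Sh_{j-1}^\nu,\lambda/20)$-narrow, and its fine estimate loses at most $\lambda/10$ times its height.

The vertices cut at stage $0$ give a path in the output diagram, and the later cuts give chains for its offsets. That path has value at least $\mathrm{OPT}-\lambda/10-o(1)\lambda$. The output is therefore at least $\mathrm{OPT}-\lambda$ with probability at least $0.9$. ∎

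*Proof of Theorem 8.* Remove the offsets by Lemma 6, and subdivide the edges at all heights that are multiples of $1/N$. The resulting diagrams have at most $S=(N/\eta)^{O(1)}$ vertices, so they are $(S,\lambda)$-narrow for every $\lambda$. Apply Lemma 13 with $\lambda=\eta/3$ and a smaller $\gamma$. The running time is bounded next.

### 5.6 Efficiency of the probing schemes

For fixed $\gamma$, Lemma 11 is applied a fixed number of times, and the resulting scheme is used only on diagrams of bounded size. All the constructions above are explicit.

In the original coordinates every slope is at most $N$. So probes with $\mu>N$, and runs in boxes with $|X|/s<1/(2N)$, are never needed, and we do not generate them. We may add one to the price of every nontrivial run, in the units of its own box, without affecting any bound above. Every remaining probe and run then has price $\Omega(N^{-2})$ in the original units. Their expected number is therefore $(N/\eta)^{O(1)}$.

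A run is evaluated once, and stored, for each of polynomially many subdiagrams. The work consists of reachability, dynamic programming, greedy hitting sets, sorting and averaging, together with maximum-entropy programs of bounded dimension. The latter need only be solved to a fixed accuracy in total variation, because any flow gives a valid candidate. Logarithms are also needed only to fixed accuracy, and random probe positions only to inverse-polynomial accuracy. The expected time is thus $(N/\eta)^{O(1)}$, with an exponent depending only on $\gamma$ and $p$. Increasing $C$ completes the proof of Theorem 8. ∎
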